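\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumitem,algorithm,algpseudocode}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Sbb}{\mathbb{S}^2}
\newcommand{\Rbb}{\mathbb{R}}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\Dist}{\mathcal{D}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\thex}{\vartheta_{\mathrm{hex}}}
\newcommand{\NT}{\texttt{NestedTerraces}}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\rot}{rot}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\conv}{conv}

\title{A Multiscale Construction on $\Sbb$ Achieving the Sharp Order of the Density Gap in Fejes T\'oth's Covering Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

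\begin{document}
\maketitle

\begin{abstract}
Fejes T\'oth's covering problem asks for the thinnest covering of the unit sphere $\Sbb$ by $N$ equal caps. The least density $\vartheta_N$ tends to $2\pi/\sqrt{27}$, the density of the hexagonal covering of the plane. The order of the gap between the two has been open: B\"or\"oczky showed that it is $\Oh(N^{-1/4})$ and that it is not $\Oh(N^{-1})$.

We prove that $\vartheta_N=2\pi/\sqrt{27}+\Theta(N^{-1/2})$. The upper bound comes from \NT{}, a construction that takes the lattice terraces recently introduced by Kabra et al.\ for the logarithmic energy, nests them dyadically, and joins them along nearly incompressible seams. The lower bound comes from an inequality for all point sets without large holes: the number of points with fewer than six Delaunay neighbors, multiplied by the total squared distortion of the edge lengths, is $\Omega(N)$. Together the two bounds show that a thinnest covering has $\Theta(N^{1/2})$ non-hexagonal Voronoi cells. The same count holds for the polyhedra with $N$ faces of least isoperimetric quotient, so Goldberg's 1935 conjecture on their shape fails for every large $N$. It also holds for optimal quadratic quantizers on $\Sbb$, which answers a question of Tisdell, Choksi, and Lu.
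\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}

Cover the unit sphere $\Sbb\subset\Rbb^3$ by $N$ closed caps of a common angular radius, and let $\alpha_N$ be the least radius for which this can be done. Fejes T\'oth's covering problem~\cite{FT} asks for $\alpha_N$, or equivalently for the least \emph{density}
\[
\vartheta_N=\tfrac12N(1-\cos\alpha_N).
\]
This is also a problem of polyhedral approximation, because $1-\cos\alpha_N$ is the least Hausdorff distance between the unit ball and an inscribed polyhedron with $N$ vertices.

Exact solutions are known only for a few small $N$. As $N\to\infty$, $\vartheta_N$ tends to $\thex=2\pi/\sqrt{27}$, the optimal density in the plane~\cite{Kershner,FT}. We call $\vartheta_N-\thex$ the \emph{gap}. It is the price of fitting a triangular lattice onto a curved surface. The best published estimates that we know of are B\"or\"oczky's~\cite{Boroczky}, stated for the Hausdorff distance. In terms of the gap they read
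\begin{equation}\label{eq:known}
N(\vartheta_N-\thex)\to\infty,\qquad \vartheta_N-\thex=\Oh(N^{-1/4}).
\end{equation}
We show that the true order is $N^{-1/2}$.

\subsection{Why Existing Methods Miss the Order of the Gap}

Earlier work follows three lines.
\begin{enumerate}[label=\textbf{\arabic*.}]
\item \textbf{Local inequalities and their stability.} Fejes T\'oth~\cite{FT} bounds the area of each Delaunay triangle separately and obtains a gap of $\Omega(N^{-1})$. Gruber~\cite{Gruber98} shows that most of a nearly optimal covering is nearly hexagonal. Neither argument measures how badly equilateral triangles fail to fit together on a sphere. B\"or\"oczky~\cite{Boroczky} detects this failure with quasiconformal maps, which gives the first statement in~\eqref{eq:known}.
\item \textbf{Lattice patches.} The standard upper bounds cut the surface into small patches and put a piece of lattice on each. Every unit of patch boundary costs a constant. The patches must shrink for their distortion to vanish, so this approach wastes more than a constant times $N^{1/2}$ caps.
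\item \textbf{Constructions for averaged costs.} For the logarithmic energy, Kabra, Dehaen, Karlova, Hamilton, Carreira, Ovsjanikov, and Barron~\cite{Kabra} group latitude rings into \emph{terraces}. The rings of a terrace have equal populations and interlock, and the strain inside the terraces is balanced against the seams between them. For the isoperimetric quotient of polyhedra, Taranovsky~\cite{Taranovsky} obtains a relative error $\Oh(N^{-1/2})$ and conjectures that the non-hexagonal faces of the optimum form a fractal-like pattern. In both problems a strained cell just adds to a sum. A covering is less tolerant: one oversized triangle fixes the radius of all $N$ caps.
\end{enumerate}

\subsection{Resolution via Nested Terraces}\label{sec:idea}

This subsection is an informal overview. Rescale the sphere to radius $R\asymp N^{1/2}$, so that neighboring centers are about $1$ apart. The aim is to waste only $\Oh(R)$ caps.

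We start from the terraces of~\cite{Kabra}. A terrace is an \emph{area-preserving} image of the triangular lattice, and an area-preserving strain changes the covering radius only to second order. The strain is least near the equator of the terrace, so each region would like its own axis. Kabra et al.\ try three axes and find that collisions along the seams outweigh the gain. We use many axes, arranged in a tree. The sphere is divided dyadically, and each cell carries a terrace aligned with that of its parent. Three costs arise.
\begin{itemize}
\item \textbf{Strain inside a terrace.} A cell of level $k$ has diameter about $2^{-k}R$ and strain $\Oh(4^{-k})$. Only the finest level pays this cost, and there it is negligible.
\item \textbf{Seams.} The seams of level $k$ have total length about $2^kR$, but the lattices meeting there differ by a strain and a rotation of only $\Oh(4^{-k})$. As in a low-angle grain boundary~\cite{RS}, they can be joined smoothly except at \emph{cores} spaced about $4^k$ apart. Level $k$ then has $\Oh(2^{-k}R)$ cores, and these numbers sum to $\Oh(R)$. We make the joins preserve area to first order.
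\item \textbf{Second-order errors.} Near a core the triangles are still slightly too large. We compress the lattice along the gradient of a Riesz potential generated by the cores. The Laplacian of this potential controls its whole Hessian, so the compression gains more than its own shear loses.
\end{itemize}
The hierarchy of seams is in the spirit of Taranovsky's picture~\cite{Taranovsky}. The incompressible joins and the compression are what produce a covering.

\subsection{Main Results}

The results are stated formally in Sections~\ref{sec:upper}--\ref{sec:app}. They hold for all sufficiently large $N$.
\begin{enumerate}[label=(\roman*)]
\item \textbf{The sharp order of the gap (Theorems~\ref{thm:upper} and~\ref{thm:main}).} There are constants $0<c<C$ with
\[
cN^{-1/2}\le\vartheta_N-\thex\le CN^{-1/2}.
\]
This improves both halves of~\eqref{eq:known}.
\item \textbf{Defects against distortion (Theorem~\ref{thm:defect}).} A point set without large holes cannot have both few defects and little distortion: the product of the two is $\Omega(N)$. Hence thinnest coverings have $\Theta(N^{1/2})$ non-hexagonal cells. Defects beyond the twelve required by Euler's formula are familiar in physics as \emph{scars}~\cite{BNT}. The inequality proves that they must occur, and gives their number up to a constant factor.
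\item \textbf{Roundest polyhedra and quantizers (Theorem~\ref{thm:app}).} A polyhedron with $N$ faces of least isoperimetric quotient has $\Theta(N^{1/2})$ non-hexagonal faces, whereas Goldberg~\cite{Goldberg} conjectured twelve. An optimal quadratic quantizer on $\Sbb$ has $\Theta(N^{1/2})$ non-hexagonal cells.
\end{enumerate}
The main text gives proof sketches. Complete proofs are in Appendices~\ref{app:upper}--\ref{app:app}.

\paragraph{Conventions.}
$S_R$ is the sphere of radius $R$, and $R$ is always large. Distances and discs on $S_R$ are geodesic, except that $|x-z|$ is the Euclidean distance in $\Rbb^3$. We write $\nabla$ for the covariant derivative and $\Delta$ for the Laplacian on $S_R$, and $D$ for derivatives in planar coordinates. The lattice $\Lambda$ is generated by $(1,0)$ and $(\frac12,\frac{\sqrt3}2)$. It has covolume $\sqrt3/2$ and covering radius $\rho=1/\sqrt3$. For a linear map $M$ from a tangent plane to $\Rbb^2$, the \emph{strain} $\str M$ is its distance from the orientation-preserving isometries. The symbols $\lesssim$, $\asymp$, $\Oh$ hide absolute constants unless we say otherwise, and $\Theta$ denotes a positive quantity. We fix a smooth function $\eta:[0,\infty)\to[0,1]$ equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$.

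\section{The \NT{} Construction}\label{sec:construction}

The construction covers $S_R$ by discs of radius $\rho$. Most of the centers are the zeros of a \emph{phase}, by which we mean a smooth map from an open subset of $S_R$ to the torus $\Rbb^2/\Lambda$. Phases can be added, and their derivatives take values in $\Rbb^2$. Algorithm~\ref{alg} lists the three stages. The parameters $\lambda\ge1$ and $L\ge10$ are absolute constants, fixed in Appendix~\ref{app:cover}.

\begin{algorithm}[ht]
\caption{\NT{}: a covering of $S_R$ by discs of radius $\rho$}\label{alg}
\begin{algorithmic}[1]
\Statex \textbf{Stage 1: terraces} (Section~\ref{sec:s1})
\State Divide $S_R$ into dyadic cells of levels $0,\dots,K$, where $K=\lceil0.3\log_2R\rceil$
\State Give each cell $q$ a terrace chart $\varphi_q$ aligned with that of its parent
\Statex \textbf{Stage 2: seams} (Section~\ref{sec:s2})
\State Join each chart to its parent along $\partial q$, away from finitely many cores
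\State Add up all levels to obtain the phase $u$ \Comment{\eqref{eq:u}}
\Statex \textbf{Stage 3: compression and centers} (Section~\ref{sec:s3})
\State Form the potential $h$ of the cores and set $v=u+\lambda\,du(\nabla h)$ \Comment{\eqref{eq:h}--\eqref{eq:v}}
\State \Return the zeros of $v$ away from the cores, and extra centers near the cores
\end{algorithmic}
\end{algorithm}

\subsection{Stage 1: A Tree of Terraces}\label{sec:s1}

\paragraph{1. Terrace Charts.}
Take any great circle as the equator, and measure longitude from a point $c$ on it. In the positively oriented coordinates $(s,t)=R\,(\text{longitude},\,\sin(\text{latitude}))$ the metric is
\begin{equation}\label{eq:metric}
(1-t^2/R^2)\,ds^2+(1-t^2/R^2)^{-1}dt^2,
\end{equation}
so these coordinates preserve area. The points with $(s,t)\in\Lambda$ lie on staggered coaxial rings, at equally spaced heights and with a common angular spacing. They form a piece of a terrace in the sense of~\cite{Kabra}. A \emph{terrace chart centered at $c$} is the map $(s,t)$ followed by a rotation of $\Rbb^2$.

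\paragraph{2. Cells.}
Divide each face of a cube circumscribed about $S_R$ into $4^k$ equal squares, and project radially. The images are the \emph{cells of level $k$}. The center $c_q$ of a cell $q$ is the image of the center of its square. Put
\[
\ell_k=2^{-k}R,\qquad\theta_k=4^{-k}=(\ell_k/R)^2,\qquad 0\le k\le K=\lceil0.3\log_2R\rceil .
\]
The projection is uniformly bi-Lipschitz. Hence the cells of level $k$ are convex geodesic quadrilaterals with sides $\asymp\ell_k$ and angles bounded away from $0$ and $\pi$. The choice of $K$ gives
\begin{equation}\label{eq:scales}
\ell_k\theta_k=8^{-k}R\ge R^{0.1}/8,\qquad\theta_K^2\le R^{-1.2}.
\end{equation}

\paragraph{3. Alignment.}
For a cell $q$ of level $0$, let $\varphi_q$ be any terrace chart centered at $c_q$. For a cell $q$ with parent $q'$, let $\varphi_q$ be a terrace chart centered at $c_q$ such that $d\varphi_q(c_q)$ is an orientation-preserving isometry nearest to $d\varphi_{q'}(c_q)$. Write $\psi_q=\varphi_q-\varphi_{q'}$.

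\begin{lemma}[A Terrace Is Close to Its Parent]\label{lem:charts}
Let $q$ have level $k$. Within distance $\ell_k/100$ of $q$,
\[
\det d\varphi_q=1,\qquad\str d\varphi_q\lesssim\theta_k,\qquad|\nabla^j\varphi_q|\lesssim\theta_k^j\quad(2\le j\le4).
\]
If $k\ge1$, then also $|\nabla^j\psi_q|\lesssim\theta_k^j$ there for $1\le j\le4$.
\end{lemma}

\subsection{Stage 2: Incompressible Seams}\label{sec:s2}

Switching from $\varphi_{q'}$ to $\varphi_q$ inside $q$ creates a jump $\psi_q$ along $\partial q$. A jump by a lattice vector is invisible to a phase. The following planar lemma removes the rest of the jump with a field that is almost divergence-free.

\begin{lemma}[Closing a Seam]\label{lem:seam}
Fix $\kappa\in(0,\frac1{10}]$. Let $d\ge1$, let $\Lambda'$ be a rotated copy of $\Lambda$, and let $y:[0,d]^2\to\Rbb^2$ be smooth with
\[
|D^jy|\lesssim d^{-j}\quad(1\le j\le4),\qquad|\dv y|\lesssim d^{-2}.
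\]
Then there are $b\in[d/3,2d/3]$ and a smooth field $V$ on $[0,d]^2\setminus Z$, where $Z=\{(0,0),(b,0),(d,0)\}$, such that:
\begin{enumerate}[label=(\roman*)]
\item $V$ vanishes outside the triangle $0\le t\le\kappa\min(s,d-s)$;
\item near each point of $([0,d]\times\{0\})\setminus Z$, the field $y-V$ is a constant vector of $\Lambda'$;
\item $|D^jV|\lesssim r^{-j}$ for $0\le j\le3$, where $r$ is the distance to $Z$;
\item $|\dv V|\lesssim d^{-2}$.
\end{enumerate}
The constants depend only on $\kappa$ and on those in the hypotheses.
\end{lemma}

Let $q$ have level $k\ge1$. Cut each side of $q$ into equal arcs of length $d\in[1/\theta_k,2/\theta_k]$, which is possible by~\eqref{eq:scales}. For such an arc $I$, use the coordinates~\eqref{eq:metric} in which $I=[0,d]\times\{0\}$ and $q$ lies on the side $t\ge0$. Let $A$ be a rotation nearest to $D\varphi_q(0,0)$. Apply Lemma~\ref{lem:seam} to $y=A^{-1}\psi_q$ and $\Lambda'=A^{-1}\Lambda$; the hypotheses are checked in Appendix~\ref{app:strain}. Set $w_I=AV$ on the triangle of (i), and $w_I=0$ elsewhere. The three points of $Z$ are \emph{cores of level $k$}.

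We fix $\kappa$ so small that the triangles belonging to $q$ lie in $q$, meet $\partial q$ only in their bases, and meet each other only at cores. An absolute $\kappa$ suffices, because the shapes of the cells are uniformly controlled. By (ii), $\psi_q-\sum_Iw_I$ vanishes modulo $\Lambda$ near every point of $\partial q$ other than a core. Extended by zero outside $q$, it is therefore a phase $\Psi_q$ on the complement of these cores. In the interior of each cell $q_0$ of level $0$, and away from all cores, define the phase
\begin{equation}\label{eq:u}
u=\varphi_{q_0}+\sum_{k=1}^K\ \sum_{q\text{ of level }k}\Psi_q\pmod\Lambda .
\end{equation}
The boundaries of the six cells of level $0$ are left unjoined. We mark them with \emph{cores of level $0$}, placed along them at spacings between $1$ and $2$. Let $Z_k$ be the set of cores of level $k$, and put $r_k(x)=\min_{z\in Z_k}|x-z|$.

\subsection{Stage 3: Compression and Centers}\label{sec:s3}

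Give each core of level $k$ the weight $m_k=2^{k/3}$, and define
\begin{equation}\label{eq:h}
h(x)=\sum_{k=0}^Km_k\sum_{z\in Z_k}|x-z|^{-1/8},\qquad
\mu(x)=\sum_{k=0}^Km_k\sum_{z\in Z_k}|x-z|^{-17/8}.
\end{equation}
The phase $u$ is smooth on the open set
\[
\Omega_L=\{x\in S_R:\ r_k(x)>Lm_k\text{ for }0\le k\le K\}.
\]
There we set
\begin{equation}\label{eq:v}
v=u+\lambda\,du(\nabla h)\pmod\Lambda.
\end{equation}
The output is $X_1\cup X_2$. The set $X_1$ consists of the zeros of $v$ within distance $\rho$ of $\Omega_{2L}$. The complement of $\Omega_{2L}$ is the union of the caps $|x-z|\le2Lm_k$ with $z\in Z_k$. We cover each such cap by $\Oh(L^2m_k^2)$ discs of radius $\rho$, and $X_2$ is the set of their centers.

\section{Covering Analysis}\label{sec:upper}

For $k\ge1$ let $\varepsilon_k=1/r_k$ where $r_k\le4/\theta_k$, and $\varepsilon_k=0$ elsewhere. Put $\varepsilon=\theta_K+\sum_{k=1}^K\varepsilon_k$. The first lemma says that $u$ has strain $\Oh(\varepsilon)$, while its density error is of second order.

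\begin{lemma}[Strain of the Joined Phase]\label{lem:strain}
On $\Omega_{10}$,
\[
\str du\lesssim\varepsilon,\qquad|\nabla^2u|\lesssim\varepsilon^2,\qquad|\nabla^3u|\lesssim\varepsilon^3,\qquad|\det du-1|\lesssim\varepsilon^2.
\]
\end{lemma}

The second lemma says that $\Delta h$ dominates all second-order errors pointwise, at a total cost of $\Oh(R)$.

\begin{lemma}[The Potential Dominates the Errors]\label{lem:potential}
On $\Omega_L$, with constants independent of $L\ge10$:
\begin{enumerate}[label=(\roman*)]
\item $\varepsilon^2\lesssim\mu$;
\item $\Delta h\ge\mu/64$, $|\nabla^2h|\lesssim\mu$, and $|\nabla^3h|\lesssim\mu/L$;
\item $|\nabla h|\lesssim L^{-1/8}$ and $\mu\lesssim1/L$.
\end{enumerate}
Moreover $\int_{\Omega_L}\mu\lesssim R$, and $|Z_k|\lesssim2^{-k}R$ for $0\le k\le K$.
\end{lemma}

\begin{theorem}[Covering with $\Oh(R)$ Extra Discs]\label{thm:upper}
For suitable absolute constants $\lambda,L$ and all large $R$, the discs of radius $1/\sqrt3$ centered at $X_1\cup X_2$ cover $S_R$, and
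\[
|X_1|+|X_2|\le\frac{8\pi}{\sqrt3}R^2+\Oh(R).
\]
\end{theorem}

\emph{Proof sketch.} Near a point of $\Omega_{2L}$, the zeros of $v$ form an almost affine lattice with covering radius at most $\rho\,(1-\frac12\lambda\Delta h+\Oh(\mu))$. The error constant does not depend on $\lambda$, so this is at most $\rho$ once $\lambda$ is large. The zeros are counted by integrating $\det dv=1+\Oh(\lambda\mu)$. Appendix~\ref{app:upper} proves the theorem and the four lemmas above.

\section{Optimality Analysis}\label{sec:lower}

From now on $R$ and $N$ are related by $4\pi R^2=\frac{\sqrt3}2N$, so that $N$ points on $S_R$ have the density of $\Lambda$.

\subsection{Defects Against Distortion}

Let $X\subset S_R$ have $N$ points and covering radius $\max_x\dist(x,X)\le H\le R$. Triangulate the faces of $\conv X$ in any way without new vertices. This \emph{Delaunay triangulation} has $2N-4$ flat triangles and $3N-6$ edges. Each triangle has circumradius at most $H$, because its plane cuts off a cap with no point of $X$ in its interior. Define
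\[
\Dist(X)=\sum_{\text{edges }e}(|e|-1)^2,\qquad n(X)=\text{the number of vertices of degree at most }5 .
\]

\begin{theorem}[Defect--Distortion Inequality]\label{thm:defect}
For every $H$ there is $c_H>0$ such that, for all large $N$, every $N$-point set $X\subset S_R$ of covering radius at most $H$ satisfies
\[
n(X)\,\Dist(X)\ge c_HN.
\]
\end{theorem}

\emph{Proof sketch.} Replace each Delaunay triangle by a unit equilateral one. The resulting flat cone surface carries a meromorphic differential of degree six, whose zeros and poles are the vertices of degree other than six; this viewpoint comes from~\cite{Thurston,ES}. The rigidity theorem of Bernand-Mantel, Muratov, and Simon~\cite{BMS} provides a conformal map to the sphere under which the differential has modulus close to $1$, except on a fraction $\Oh(\Dist/N)$ of the area. Cutting the differential off on that set removes its poles and creates a $\bar\partial$-error of size $\Oh(\sqrt{n\Dist/N})$. The sphere has no nonzero holomorphic differential of degree six, so this error cannot be small. See Appendix~\ref{app:defect}.

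\begin{corollary}[Counting Defects]\label{cor:count}
In the setting of Theorem~\ref{thm:defect}, $\Dist(X)\gtrsim N^{1/2}$. If also $\Dist(X)\le C_0N^{1/2}$, then $\Omega(N^{1/2})$ Voronoi cells of $X$ have at most five sides, and only $\Oh(N^{1/2})$ are not hexagons. The constants depend on $H$ and $C_0$.
\end{corollary}

\subsection{The \texorpdfstring{$\Theta(N^{-1/2})$}{Sharp} Gap}

\begin{theorem}[Thinnest Coverings of the Sphere]\label{thm:main}
As $N\to\infty$,
\[
\vartheta_N=\frac{2\pi}{\sqrt{27}}+\Theta(N^{-1/2}),\qquad
\alpha_N=\Bigl(\frac{8\pi}{\sqrt{27}\,N}\Bigr)^{1/2}+\Theta(N^{-1}).
\]
Equivalently, the least Hausdorff distance from the unit ball to an inscribed polyhedron with $N$ vertices is $\frac{4\pi}{\sqrt{27}}N^{-1}+\Theta(N^{-3/2})$. Every thinnest covering has $\Theta(N^{1/2})$ non-hexagonal Voronoi cells.
\end{theorem}

\emph{Proof sketch.} Theorem~\ref{thm:upper} bounds the gap from above. A stable form of Fejes T\'oth's area bound shows that the centers of a thinnest covering satisfy $\Dist\lesssim N(\vartheta_N-\thex)+\Oh(1)$. Corollary~\ref{cor:count} then gives the lower bound and the number of defects. See Appendix~\ref{app:main}.

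\section{An Application to Roundest Polyhedra and Quantizers}\label{sec:app}

A convex polyhedron with $N$ faces is \emph{roundest} if it minimizes $(\text{area})^3/(\text{volume})^2$ among such polyhedra. Goldberg~\cite{Goldberg} conjectured that roundest polyhedra are \emph{medial}, which for $N\ge14$ means that they have twelve pentagons and $N-12$ hexagons. Computation has cast doubt on this: Schoen's candidate for $N=33$ has a heptagon~\cite{Schoen}. Taranovsky~\cite{Taranovsky} conjectures many non-hexagonal faces for large $N$. We know of no earlier proof that their number is unbounded.

An \emph{optimal quadratic quantizer} is an $N$-point set minimizing $\int_{\Sbb}\dist(x,X)^2\,dx$. Tisdell, Choksi, and Lu~\cite{TCL} ask whether optimal quantizers on a closed surface have fewer than order $N^{1/2}$ non-hexagonal cells. They prove the bound $\Oh(N^{1/4})$ on the hexagonal torus and name the sphere as their goal. On the sphere the answer is negative.

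\begin{theorem}[Defects of Roundest Polyhedra and Quantizers]\label{thm:app}
There are constants $0<c<C$ such that, for all large $N$:
\begin{enumerate}[label=(\roman*)]
\item every roundest polyhedron with $N$ faces has at least $cN^{1/2}$ faces with at most five sides, and at most $CN^{1/2}$ faces that are not hexagons;
\item the same bounds hold for the Voronoi cells of every optimal quadratic quantizer with $N$ points on $\Sbb$.
\end{enumerate}
In particular, Goldberg's conjecture holds for only finitely many $N$.
\end{theorem}

\emph{Proof sketch.} For sets without large holes, the excess of either cost over its hexagonal value is comparable to $\Dist$. A thinnest covering is a competitor with $\Dist=\Oh(N^{1/2})$, so the optimum has $\Dist=\Oh(N^{1/2})$ too. Now apply Corollary~\ref{cor:count}. See Appendix~\ref{app:app}.

\section{Conclusion and Future Work}

Nested terraces cover the sphere with $\Oh(N^{1/2})$ more caps than the planar density predicts, and the defect--distortion inequality shows that this order cannot be lowered. Our constants are not explicit, and we have not shown that $N^{1/2}(\vartheta_N-\thex)$ converges. The proofs count the defects of an optimal configuration but do not locate them, so it remains open whether they form a hierarchy of seams. It would also be natural to extend the results to the Hausdorff approximation of other smooth convex bodies.

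\paragraph{AI methodology.} This paper was written by an AI model. The proofs use no computer calculation and have not been independently refereed.

\appendix

\section{Proofs for the Covering Analysis}\label{app:upper}

\subsection{Proof of Lemma~\ref{lem:charts}}

On the unit sphere a terrace chart $\varphi$ is smooth on the closed disc of radius $1$ about its center. By~\eqref{eq:metric}, the metric agrees with the Euclidean one to first order at the center, so $\nabla^2\varphi$ vanishes there. After scaling, on the disc of radius $\ell\le R$ in $S_R$,
\begin{equation}\label{eq:chart}
\str d\varphi\lesssim\ell^2/R^2,\qquad|\nabla^2\varphi|\lesssim\ell/R^2,\qquad|\nabla^j\varphi|\lesssim R^{1-j}\quad(j=3,4).
\end{equation}
A cell of level $0$ lies within $R\arccos(1/\sqrt3)<0.96R$ of its center. A cell of level $k\ge1$ lies within $\sqrt2\,\ell_k$ of its center. So~\eqref{eq:chart} applies on the stated neighborhood with $\ell\lesssim\ell_k$.

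By~\eqref{eq:scales}, $\ell_k/R^2=\theta_k/\ell_k\le\theta_k^2$ and $R^{-1}\le\theta_k^{3/2}$. The latter gives $R^{1-j}\le\theta_k^j$ for $j\ge3$. This proves the bounds on $\varphi_q$. Applied to $q$ and $q'$, they give the bounds on $\nabla^j\psi_q$ for $j\ge2$. Finally $|d\psi_q(c_q)|=\str d\varphi_{q'}(c_q)\lesssim\theta_k$. Integrating $|\nabla^2\psi_q|\lesssim\ell_k/R^2$ along paths of length $\Oh(\ell_k)$ gives $|d\psi_q|\lesssim\theta_k$ throughout. \qed

\subsection{Proof of Lemma~\ref{lem:seam}}

\emph{Step 1: lattice jumps with the correct flux.} Choose $n_0\in\Lambda'$ within distance $1$ of $y(0,0)$, and a unit vector $e\in\Lambda'$ with second coordinate $e_2\ge\frac12$. Let $m=\Oh(1)$ be the mean of the second coordinate of $y-n_0$ over $[0,d]\times\{0\}$. Write $m/e_2=i+3\beta$ with $i\in\mathbb Z$ and $\beta\in[\frac13,\frac23)$, and put $b=\beta d$. Define
\[
J(s,t)=\begin{cases}y(s,t)-n_0-(i+3)e,&s<b,\\ y(s,t)-n_0-ie,&s>b.\end{cases}
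\]
Then $|J|\lesssim1$ and $\int_0^dJ_2(s,0)\,ds=0$.

\emph{Step 2: a stream function.} Write $\rot\Gamma=(\partial_t\Gamma,-\partial_s\Gamma)$, and set
\[
\Gamma(s,t)=-\int_0^sJ_2(\sigma,0)\,d\sigma+\int_0^tJ_1(s,\tau)\,d\tau,\qquad G(s,t)=\int_0^t\dv y(s,\tau)\,d\tau .
\]
On each of the strips $0<s<b$ and $b<s<d$, differentiation gives
\begin{equation}\label{eq:stream}
J=\rot\Gamma+(0,G).
\end{equation}
The hypotheses give $|G|\lesssim td^{-2}$, and $|D^jG|\lesssim d^{-j}$ for $0\le j\le3$. By~\eqref{eq:stream}, $|D^j\Gamma|\lesssim d^{1-j}$ on each strip for $1\le j\le4$. By Step~1, $\Gamma(0,0)=\Gamma(d,0)=0$ and $|\Gamma(b,0)|\lesssim d$. Let
\[
B(s,t)=\Gamma(b,0)\,\eta\Bigl(\frac{4\,|(s-b,t)|}{\kappa d}\Bigr).
\]
This function is smooth, vanishes outside the triangle in (i), and satisfies $|D^jB|\lesssim d^{1-j}$. On each strip $\Gamma-B$ has bounded gradient and vanishes at both lower corners. Since $r\le2d$, we obtain
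\begin{equation}\label{eq:GB}
|D^j(\Gamma-B)|\lesssim r^{1-j}\qquad(0\le j\le4).
\end{equation}

\emph{Step 3: cutting off.} On the strip over $(s_0,s_1)\in\{(0,b),(b,d)\}$ put
\[
\delta(s)=\kappa(s-s_0)(s_1-s)/d,\qquad\chi(s,t)=\eta\bigl(t/\delta(s)\bigr).
\]
The function $\delta$ lies between $\kappa/6$ and $\kappa$ times $\min(s-s_0,s_1-s)$. On the support of $\chi$ we therefore have $t\le\delta\asymp r$, and $|D^j\chi|\lesssim r^{-j}$. Define
\[
V=\rot\bigl(\chi(\Gamma-B)+B\bigr)+(0,\chi G).
\]
The cutoff $\chi$ vanishes near every point with $s\in\{0,b,d\}$ and $t>0$. So $V$ is smooth off $Z$, and it satisfies (i). Near a point of the base outside $Z$ we have $\chi=1$, so $V=J$ by~\eqref{eq:stream}. This is (ii). The product rule and~\eqref{eq:GB} give (iii). Finally
\[
\dv V=\partial_t(\chi G)=\chi\dv y+G\,\partial_t\chi=\Oh(d^{-2}),
\]
because $|G|\lesssim\delta d^{-2}$ and $|\partial_t\chi|\lesssim1/\delta$ on the support of $\chi$. \qed

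\subsection{Proof of Lemma~\ref{lem:strain}}\label{app:strain}

\emph{The hypotheses of Lemma~\ref{lem:seam}.} Let $I$ be an arc of a cell $q$ of level $k\ge1$. By~\eqref{eq:scales}, $d=o(\ell_k)$, so the coordinate square $[0,d]^2$ lies in the neighborhood covered by Lemma~\ref{lem:charts}. The coordinates $(s,t)$ of $I$ are themselves a terrace chart, and by~\eqref{eq:chart} they obey the same bounds as $\varphi_q$ on this square. The chain rule gives $|D^jy|\lesssim\theta_k^j\asymp d^{-j}$ for $1\le j\le4$. It also gives $|D^2\varphi_q|\lesssim\theta_k^2$, so on the square
\begin{equation}\label{eq:A}
D\varphi_q=A+\Oh(\theta_k),\qquad D\varphi_{q'}=A+\Oh(\theta_k).
\end{equation}
Each of $A^{-1}D\varphi_q$ and $A^{-1}D\varphi_{q'}$ thus has the form $\mathrm{Id}+E$ with $|E|\lesssim\theta_k$. Both have determinant $1$, so $\operatorname{tr}E=-\det E=\Oh(\theta_k^2)$. Subtracting the two traces gives $|\dv y|\lesssim d^{-2}$.

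\emph{Derivatives of $u$.} The function $\varepsilon$ is upper semicontinuous on $\Omega_{10}$, and $u$ is smooth there. It therefore suffices to treat points $x$ that lie on the boundary of no cell and no triangle. Let $q_0\supset\dots\supset q_K$ be the cells containing $x$. Near $x$ the sum~\eqref{eq:u} telescopes to
\[
u=\varphi_{q_K}-\sum_{k=1}^Kw_k,
\]
where $w_k=w_I$ if $x$ lies in the triangle of an arc $I$ of $q_k$, and $w_k=0$ otherwise. In the first case $r_k(x)\le4/\theta_k$, so $\theta_k\lesssim\varepsilon_k=1/r_k$ at $x$. Lemma~\ref{lem:seam}(iii) and the chain rule give $|\nabla^jw_k|\lesssim\varepsilon_k^j$ for $j=1,2,3$. Together with Lemma~\ref{lem:charts} for $q_K$, this proves the first three estimates.

\emph{The determinant.} Expanding,
\[
\det du=1-\sum_k\langle\operatorname{cof}d\varphi_{q_K},dw_k\rangle+\Oh(\varepsilon^2).
\]
Each term of the sum can be computed in any positively oriented area-preserving coordinates. For the $k$th term we use those of its arc $I$. By Lemma~\ref{lem:charts}, $|d\varphi_{q_K}-d\varphi_{q_k}|\lesssim\sum_{i>k}\theta_i\lesssim\theta_k$, so~\eqref{eq:A} gives $D\varphi_{q_K}=A+\Oh(\theta_k)$ at $x$. Since $\operatorname{cof}A=A$, the term equals
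\[
\langle A+\Oh(\theta_k),\,A\,DV\rangle=\dv V+\Oh(\theta_k\varepsilon_k)=\Oh(\varepsilon_k^2).
\]
Finally $\sum_k\varepsilon_k^2\le\varepsilon^2$. \qed

\subsection{Proof of Lemma~\ref{lem:potential}}

\emph{Counting cores.} The cores of level $k$ lie on the projections of the grid lines of the cube faces. A Euclidean ball of radius $t\le2R$ meets $\Oh(1+t/\ell_k)$ of these arcs, and it contains $\Oh(1+\theta_kt)$ cores of each. Since $1/\ell_k\le\theta_k$ and $t/\ell_k\le2^{k+1}$,
\begin{equation}\label{eq:count}
|\{z\in Z_k:|x-z|\le t\}|\lesssim1+2^{-k}t .
\end{equation}
In particular $|Z_k|\lesssim2^{-k}R$, and~\eqref{eq:count} holds for all $t>0$.

(i) Where $\varepsilon_k\ne0$ we have $\varepsilon_k^2=r_k^{1/8}r_k^{-17/8}\lesssim2^{k/4}r_k^{-17/8}$. By the Cauchy--Schwarz inequality,
\[
\Bigl(\sum_k\varepsilon_k\Bigr)^2\lesssim\sum_k2^{k/12}\varepsilon_k^2\lesssim\sum_km_kr_k^{-17/8}\le\mu.
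\]
Also $|Z_0|\gtrsim R$, so $\mu\gtrsim R^{-9/8}\ge\theta_K^2$ by~\eqref{eq:scales}.

(ii) For $r=|x-z|$ and $a=\frac18$, direct computation on $S_R$ gives
\[
\Delta r^{-a}=a^2r^{-a-2}+\frac{a(2-a)}{4R^2}\,r^{-a}\ge a^2r^{-a-2}.
\]
Since $r\le2R$, we also have $|\nabla^jr^{-a}|\lesssim r^{-a-j}$ for $j\le3$. Now sum over the cores, using $r>L$ when $j=3$.

(iii) Apply~\eqref{eq:count} to dyadic shells starting at radius $Lm_k$:
\[
\sum_km_k\sum_{z\in Z_k}|x-z|^{-9/8}\lesssim\sum_km_k\bigl((Lm_k)^{-9/8}+2^{-k}(Lm_k)^{-1/8}\bigr)\lesssim L^{-1/8}.
\]
The left side dominates both $|\nabla h|$ and $L\mu$.

Finally, the integral of $|x-z|^{-17/8}$ over $|x-z|\ge1$ is $\Oh(1)$. Hence $\int_{\Omega_L}\mu\lesssim\sum_km_k2^{-k}R\lesssim R$. \qed

\subsection{Proof of Theorem~\ref{thm:upper}}\label{app:cover}

\emph{Step 1: the compressed phase.} Given $\lambda\ge1$, Lemma~\ref{lem:potential} lets us take $L\ge\max(10,\lambda)$ so large that $\lambda|\nabla h|\le1$ on $\Omega_L$ and $\lambda^2\mu$ is smaller there than any prescribed absolute constant. Under these conditions the implied constants in Steps~1 and~2 depend on neither $\lambda$ nor $L$.

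Differentiating~\eqref{eq:v}, and regarding $\nabla^2h$ as an endomorphism of the tangent plane, we get from Lemmas~\ref{lem:strain} and~\ref{lem:potential}
\begin{align*}
dv&=du\circ(\mathrm{Id}+\lambda\nabla^2h)+\lambda\nabla^2u(\nabla h,\cdot)=du\circ(\mathrm{Id}+\lambda\nabla^2h)+\Oh(\mu),\\
|\nabla^2v|&\lesssim|\nabla^2u|+\lambda\bigl(|\nabla^3u||\nabla h|+|\nabla^2u||\nabla^2h|+|du||\nabla^3h|\bigr).
\end{align*}
Since $\varepsilon^2\lesssim\mu$ and $\lambda^2\mu^2\le\mu$, it follows that on $\Omega_L$
\begin{equation}\label{eq:vbounds}
(\str dv)^2\lesssim\mu,\qquad|\nabla^2v|\lesssim\mu,\qquad\det dv=1+\lambda\Delta h+\Oh(\mu).
\end{equation}

\emph{Step 2: the discs cover.} Let $x\in\Omega_{2L}$. The disc of radius $5$ about $x$ lies in $\Omega_L$, and $\mu$ varies on it by a bounded factor. In this step $\mu$ and $\Delta h$ denote the values at $x$. Lift $v$ on the disc to an $\Rbb^2$-valued map $\tilde v$, and put $M=dv(x)$. Taylor's formula along geodesics gives
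\[
\tilde v(\exp_x\xi)=\tilde v(x)+M\xi+E(\xi),\qquad|E(\xi)|\lesssim\mu\quad(|\xi|\le2).
\]
The lattice $M^{-1}\Lambda$ tiles the plane by congruent triangles, and every point of a triangle is within the circumradius of some vertex. The ratio of the circumradius to the square root of the area is a smooth function of the triangle, minimal at equilateral triangles. So the circumradius here is $\rho(\det M)^{-1/2}\bigl(1+\Oh((\str M)^2)\bigr)$. By~\eqref{eq:vbounds} there is therefore $\xi_0$ with
\[
\tilde v(x)+M\xi_0\in\Lambda,\qquad|\xi_0|\le\rho\bigl(1-\tfrac12\lambda\Delta h+\Oh(\mu)\bigr).
\]
The continuous map $\xi\mapsto\xi_0-M^{-1}E(\xi)$ sends a closed disc of radius $\Oh(\mu)$ about $\xi_0$ into itself. By Brouwer's theorem it has a fixed point $\xi$, and $\exp_x\xi$ is then a zero of $v$. Its distance from $x$ is at most
\[
\rho\,(1-\lambda\mu/128+C_1\mu),
\]
where $C_1\ge1$ is absolute. Fix $\lambda=128C_1$, and then fix $L$. Every point of $\Omega_{2L}$ is now within $\rho$ of $X_1$, and $X_2$ takes care of the rest of the sphere.

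\emph{Step 3: the number of discs.} Let $p\in X_1$. The disc of radius $4$ about $p$ lies in $\Omega_L$. Let $\tilde v_p$ be the lift of $v$ on this disc with $\tilde v_p(p)=0$. Since $\mu$ is small and $R$ is large, \eqref{eq:vbounds} shows that $\tilde v_p$ is $C^1$-close to a rotation in normal coordinates. It is therefore injective, and it maps some set $U_p$, contained in the unit disc about $p$, diffeomorphically onto the open Voronoi hexagon $\mathcal H$ of $\Lambda$ at $0$.

The sets $U_p$ are disjoint. Indeed, suppose that $x\in U_p\cap U_{p'}$. The unit disc about $p'$ then lies in the domain of $\tilde v_p$, and on it $\tilde v_p-\tilde v_{p'}$ is the constant $\tilde v_p(p')\in\Lambda$. The point $\tilde v_p(x)$ lies in both $\mathcal H$ and $\mathcal H+\tilde v_p(p')$. Hence $\tilde v_p(p')=0$, and $p'=p$ by injectivity. It follows that
\[
\frac{\sqrt3}2|X_1|=\sum_p\int_{U_p}\det dv\le\int_{\Omega_L}\bigl(1+\Oh(\lambda\mu)\bigr)\le4\pi R^2+\Oh(R).
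\]
Finally $|X_2|\lesssim\sum_k2^{-k}R\,L^2\,2^{2k/3}=\Oh(R)$. \qed

\section{Proofs for the Optimality Analysis}\label{app:lower}

We use the following published result. Maps into a sphere are regarded as $\Rbb^3$-valued, and $|\cdot|$ is the Hilbert--Schmidt norm.

\begin{theorem}[Bernand-Mantel--Muratov--Simon~\cite{BMS}; see also {\cite[Theorem~1.1]{Topping}}]\label{thm:bms}
There is an absolute constant $C$ such that for every $\phi\in W^{1,2}(\Sbb,\Sbb)$ of degree one there is a M\"obius map $\phi_0$ with
\[
\int_{\Sbb}|d\phi-d\phi_0|^2\le C\Bigl(\frac12\int_{\Sbb}|d\phi|^2-4\pi\Bigr).
\]
\end{theorem}

We also need an elementary bound.

\begin{lemma}[Each Defect Costs a Constant]\label{lem:local}
For large $N$, at most $\Oh(\Dist(X))$ points of $X$ have degree other than six or a non-hexagonal Voronoi cell. In particular $1\le n(X)\lesssim\Dist(X)$.
\end{lemma}

\begin{proof}
Let $\delta_0$ be a small absolute constant, and suppose that all edges of all triangles at $p$ have length within $\delta_0$ of $1$. The corresponding spherical triangles have angles close to $\pi/3$, and their angles at $p$ sum to $2\pi$. So there are six of them. Each contains its circumcenter in its interior, so the six circumcenters are distinct. They are the vertices of the Voronoi cell of $p$.

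At most $\Dist/\delta_0^2$ edges violate the length condition, and each affects at most four points. Finally, Euler's formula gives $\sum_p(6-\deg p)=12$, so $n\ge1$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:defect}}\label{app:defect}

In this proof the constants may depend on $H$.

\emph{Step 1: the equilateral surface.} Glue unit equilateral triangles in the pattern of the Delaunay triangulation. The result $\Sigma$ is a topological sphere, flat except for a cone angle $j\pi/3$ at each vertex of degree $j$. Define a homeomorphism $F:\Sigma\to S_R$ by mapping each equilateral triangle affinely onto its Delaunay triangle $T$ and then projecting radially. Orient $\Sigma$ so that $F$ preserves orientation.

The Gram matrix of the affine map differs from the identity by a linear function of the three numbers $|e|^2-1$. Its singular values are therefore $1+\Oh\bigl(\sum_{e\subset T}\bigl||e|-1\bigr|\bigr)$. The radial projection of $T$ has singular values $1+\Oh(R^{-2})$. So the singular values $\sigma_1\ge\sigma_2$ of $dF$ satisfy
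\begin{equation}\label{eq:sv}
\int_\Sigma(\sigma_1-1)^2+(\sigma_2-1)^2\lesssim\Dist+NR^{-4}\lesssim\Dist,
\end{equation}
where the last step uses Lemma~\ref{lem:local}.

\emph{Step 2: a conformal map that is nearly an isometry.} The flat metric makes $\Sigma$ a Riemann surface. At a vertex of degree $j$ a holomorphic coordinate is $w^{6/j}$, where $w$ is a flat coordinate vanishing at the vertex. By uniformization there is a biholomorphic map $\Phi_0:\Sigma\to\Sbb$.

The map $\phi=R^{-1}F\circ\Phi_0^{-1}$ is a homeomorphism of degree one. It is locally Lipschitz off a finite set, and its Dirichlet integral is finite by conformal invariance. Hence $\phi\in W^{1,2}$. Since $\int_\Sigma\sigma_1\sigma_2=4\pi R^2$,
\[
\frac12\int_{\Sbb}|d\phi|^2-4\pi=\frac1{2R^2}\int_\Sigma(\sigma_1-\sigma_2)^2\lesssim\frac{\Dist}{R^2}.
\]
Take $\phi_0$ from Theorem~\ref{thm:bms}, and put $\Phi=R\,\phi_0\circ\Phi_0$. This is a conformal map $\Sigma\to S_R$ with $\int_\Sigma|dF-d\Phi|^2\lesssim\Dist$. Let $f$ be the common singular value of $d\Phi$. Then $|f-\sigma_1|\le|dF-d\Phi|$, so~\eqref{eq:sv} gives $\int_\Sigma(f-1)^2\lesssim\Dist$.

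Identify $\Sigma$ with $\Sbb$ by $\Phi/R$. Put $U=-6\log f$ and $E=\{|U|>\frac12\}$. On $E$ we have $f^2\lesssim(f-1)^2$, so the area of $E$ in $\Sbb$ satisfies
\begin{equation}\label{eq:E}
|E|=R^{-2}\int_{E\subset\Sigma}f^2\lesssim\Dist/N.
\end{equation}
It remains to prove that $n|E|\gtrsim1$. Since $n\ge1$, we may assume that $|E|\le\pi$.

\emph{Step 3: the differential of degree six.} On each triangle of $\Sigma$ choose a positively oriented flat coordinate $w$ in which one side is horizontal. Across an edge these coordinates differ by a translation and by multiplication with a sixth root of unity. So $(dw)^6$ is a globally defined meromorphic differential. It has order $j-6$ at a vertex of degree $j$, and no other zeros or poles.

Let $z$ be a stereographic coordinate on $\Sbb$ for which $z=\infty$ is not a vertex. Write $(dw)^6=(2R)^6P(z)(dz)^6$, with $P$ meromorphic. The metric of $S_R$ is $2R|dz|/(1+|z|^2)=f\,|dw|$, so
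\begin{equation}\label{eq:U}
U=\log|P|+6\log(1+|z|^2).
\end{equation}
As distributions on $\Sbb$, therefore,
\[
\Delta U=6+2\pi\sum_p(\deg p-6)\,\delta_p .
\]
All degrees are at least $3$ and $\sum_p(6-\deg p)=12$, so $\sum_p|\deg p-6|\le6n$. Thus $\Delta U$ is a measure of total variation $\Oh(n)$.

Take a smooth nondecreasing function $\tau$ with $\tau'=1$ on $[-1,1]$ and $\tau'=0$ outside $[-2,2]$. Then $\tau(U)$ is bounded, and it is smooth on $\Sbb$ because it is constant near the zeros and poles. Using it as a test function gives
\begin{equation}\label{eq:grad}
\int_{\{|U|\le1\}}|\nabla U|^2\le\int_{\Sbb}\tau'(U)|\nabla U|^2=-\langle\Delta U,\tau(U)\rangle\lesssim n .
\end{equation}

\emph{Step 4: the Cauchy formula.} Let $g=P\,\eta(|U|)$. This function vanishes near the zeros and poles of $P$, so it is smooth on $\mathbb C$. By~\eqref{eq:U}, $|P|\asymp(1+|z|^2)^{-6}$ on $\{|U|\le1\}$. In particular $g\to0$ at infinity, and the Cauchy--Pompeiu formula reads
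\[
g(z)=\frac1\pi\int_{\mathbb C}\frac{\bar\partial g(\zeta)}{z-\zeta}\,dA(\zeta).
\]
Integrate its absolute value over $|z|\le1$, and use $\int_{|z|\le1}|z-\zeta|^{-1}dA(z)\le2\pi$. Since $\bar\partial g=P\,\eta'(|U|)\,\bar\partial|U|$, we get
\[
\int_{|z|\le1}|g|\,dA\le2\int_{\mathbb C}|\bar\partial g|\,dA\lesssim\int_{\{1/2<|U|<1\}}|\nabla U|\lesssim(n|E|)^{1/2}.
\]
The third integral is taken in the metric of $\Sbb$; the decay of $P$ absorbs the conformal factor. The last step uses Cauchy--Schwarz and~\eqref{eq:grad}.

On the other hand, the part of the hemisphere $|z|\le1$ outside $E$ has spherical area at least $\pi$, and $|g|\gtrsim1$ on it. So the left side is $\gtrsim1$. Thus $n|E|\gtrsim1$, and~\eqref{eq:E} completes the proof. \qed

\subsection{Proofs of Corollary~\ref{cor:count} and Theorem~\ref{thm:main}}\label{app:main}

\begin{proof}[Proof of Corollary~\ref{cor:count}]
Lemma~\ref{lem:local} and Theorem~\ref{thm:defect} give $\Dist^2\gtrsim n\Dist\gtrsim N$. If $\Dist\le C_0N^{1/2}$, then the theorem gives $n\gtrsim N^{1/2}$. The Voronoi cell of $p$ has at most $\deg p$ sides, since its sides correspond to the edges of $\conv X$ at $p$. The upper bound is Lemma~\ref{lem:local}.
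\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $\gamma=\sqrt3\,R\alpha_N$. Since $N=\frac{8\pi}{\sqrt3}R^2$, Theorem~\ref{thm:upper} covers $S_{R-C}$ with at most $N$ discs of radius $\rho$, for a suitable constant $C$. Hence $\alpha_N\le\rho/(R-C)$, that is,
\begin{equation}\label{eq:gamma}
\gamma\le1+\Oh(N^{-1/2}).
\end{equation}
Also $\alpha_N=\gamma\,(8\pi/(\sqrt{27}N))^{1/2}$ and $\vartheta_N=\thex\gamma^2+\Oh(N^{-1})$. The two expansions will follow once we show that $\gamma^2-1\gtrsim N^{-1/2}$.

Let $X\subset S_R$ be an $N$-point set with the least covering radius, $\gamma/\sqrt3\le1$. Consider a Delaunay triangle with sides $a_1,a_2,a_3$, mean side $\bar a$, and area $|T|$. The sum of the squared sides of a triangle is at most nine times its squared circumradius, so $\bar a\le\gamma$. The Finsler--Hadwiger inequality~\cite{FH} states that $4\sqrt3\,|T|\le\sum_ia_i^2-\sum_{i<j}(a_i-a_j)^2$. Therefore
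\[
3\gamma^2-4\sqrt3\,|T|\ge3(\gamma^2-\bar a^2)+2\sum_i(a_i-\bar a)^2\ge\sum_i(a_i-\gamma)^2 .
\]
The $2N-4$ flat triangles have total area $4\pi R^2(1+\Oh(R^{-2}))=\frac{\sqrt3}2N+\Oh(1)$. Summing over them,
\[
\sum_e(|e|-\gamma)^2\le3N(\gamma^2-1)+\Oh(1).
\]
In particular $\gamma^2\ge1-\Oh(1/N)$. With~\eqref{eq:gamma} this gives $N(\gamma-1)^2=\Oh(1)$, and so
\begin{equation}\label{eq:Dcover}
\Dist(X)\le6N(\gamma^2-1)+\Oh(1)\lesssim N^{1/2}.
\end{equation}
Corollary~\ref{cor:count} gives $\Dist(X)\gtrsim N^{1/2}$, and hence $\gamma^2-1\gtrsim N^{-1/2}$. It also gives the number of non-hexagonal cells.
\end{proof}

\section{Proof for the Application}\label{app:app}

\subsection{A Common Form of the Two Problems}

By Lindel\"of's theorem~\cite[\S18.3]{GruberBook}, among convex polyhedra with given outer face normals, exactly those circumscribed about a ball have the least isoperimetric quotient. Suppose that a polyhedron is circumscribed about $S_R$, and let $X$ be its set of contact points. Its face $F_p$ at $p\in X$ is the central projection of the Voronoi cell of $p$. Its area is $\int_{S_R}\sec^3(\dist(x,X)/R)\,dx$, and its volume is $R/3$ times its area. Both parts of Theorem~\ref{thm:app} therefore concern the $N$-point minimizers of
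\[
\En(X)=\int_{S_R}W\bigl(\dist(x,X)\bigr)\,dx,\qquad W(t)=\tfrac23R^2\bigl(\sec^3(t/R)-1\bigr)\quad\text{or}\quad W(t)=t^2 .
\]
In the first case we set $W=\infty$ for $t\ge\pi R/2$. In both cases $W(t)-t^2$ is nonnegative and nondecreasing, and $W(t)=t^2(1+\Oh(t^2/R^2))$ for $t\le R$.

\subsection{A Stable Moment Inequality}

The next lemma is a quantitative version, for a single triangle, of the convexity argument behind Fejes T\'oth's theorem on sums of moments~\cite{FT}. Put
\[
\nu=\frac5{18},\qquad g(\omega)=\frac{3\sin\omega}{2+\cos\omega},
\]
and let $\tilde g$ be the affine function tangent to $g$ at $\pi/3$. For a plane triangle $T$ with apex $0$ and apex angle $\omega\in[0,\pi)$, define its \emph{slack}
\[
\mathsf s(T)=\int_T(|x|^2-\nu)\,dx+\frac{\nu^2}4\,\tilde g(\omega).
\]

\begin{lemma}[The Slack Controls the Height]\label{lem:slack}
If the base of $T$ lies on a line at distance $a>0$ from the apex, then $\mathsf s(T)\gtrsim\min\{1,(a-\frac12)^2\}$. The slack of the equilateral triangle of height $\frac12$ is zero.
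\end{lemma}

\begin{proof}
We have $g''=6\sin\omega\,(\cos\omega-1)/(2+\cos\omega)^3<0$ on $(0,\pi)$. Hence $\tilde g-g\gtrsim(\omega-\pi/3)^2$ on $[0,\pi]$. If $\omega=0$, the slack is the positive constant $\nu^2\tilde g(0)/4$.

Otherwise let the base have endpoints $(at_1,a)$ and $(at_2,a)$ with $w=t_2-t_1>0$. Then $\cot\omega=(1+t_1t_2)/w$ and $|T|=a^2w/2$. Integration gives
\[
\int_T|x|^2dx=\frac{a^4w}4\Bigl(1+t_1t_2+\frac{w^2}3\Bigr)=\beta|T|^2,\qquad\beta=\cot\omega+\frac w3 .
\]
For a given apex angle and height, the isosceles triangle has the shortest base. So $w\ge2\tan(\omega/2)$, which is equivalent to $\beta\ge1/g(\omega)$. Completing the square,
\[
\mathsf s=\beta\Bigl(|T|-\frac\nu{2\beta}\Bigr)^2+\frac{\nu^2}4\Bigl(g(\omega)-\frac1\beta\Bigr)+\frac{\nu^2}4\bigl(\tilde g(\omega)-g(\omega)\bigr),
\]
and all three terms are nonnegative.

Suppose that $\mathsf s$ is small. The third term gives $\omega=\pi/3+\Oh(\sqrt{\mathsf s})$. The second then gives $1/\beta=3\sqrt3/5+\Oh(\sqrt{\mathsf s})$, so that $w=2/\sqrt3+\Oh(\sqrt{\mathsf s})$. The first gives $|T|=\sqrt3/12+\Oh(\sqrt{\mathsf s})$. Hence $a^2=2|T|/w=\frac14+\Oh(\sqrt{\mathsf s})$. For the equilateral triangle of height $\frac12$ all three terms vanish.
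\end{proof}

\subsection{Proof of Theorem~\ref{thm:app}}

\emph{Step 1: the cost as a sum of slacks.} Let $X\subset S_R$ have $N$ points, covering radius $H\le R$, and $\En(X)\lesssim N$. To each oriented Delaunay edge $(p,p')$ attach the triangle in $F_p$ with apex $p$ and base $F_p\cap F_{p'}$. The base lies on a line at distance
\[
a=R\tan\frac{\dist(p,p')}{2R}
\]
from $p$. It is a single point if the edge is a diagonal of a face of $\conv X$. These $6N-12$ triangles tile the faces, and their apex angles sum to $2\pi N$. Thus $\sum\tilde g(\omega)=6N\cdot3\sqrt3/5+\Oh(1)$. Central projection gives
\[
\sum_p\int_{F_p}|x-p|^2dx=\En(X)\bigl(1+\Oh(H^2/R^2)\bigr),\qquad\sum_p|F_p|=4\pi R^2+\Oh\bigl(\En(X)/R^2\bigr).
\]
Let $\mathsf S(X)$ be the sum of all slacks. Since $\nu\frac{\sqrt3}2-\frac32\nu^2\cdot\frac{3\sqrt3}5=\frac{5\sqrt3}{72}$, we obtain
\begin{equation}\label{eq:slack}
\En(X)=\frac{5\sqrt3}{72}N+\mathsf S(X)+\Oh(1+H^2).
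\end{equation}

\emph{Step 2: a competitor.} Let $Y$ be the set of centers of a thinnest covering. Its covering radius is at most $1$, so $\En(Y)\lesssim N$ and all its slacks are $\Oh(1)$. Consider an oriented edge, and suppose that the five edges of the two adjacent Delaunay triangles have lengths close to $1$. The attached triangle then differs from the equilateral triangle of height $\frac12$ by $\Oh\bigl(\sum\bigl||e|-1\bigr|+R^{-1}\bigr)$, where the sum runs over those five edges. The slack is smooth and nonnegative, and it vanishes at that equilateral triangle. It is therefore $\Oh\bigl(\sum(|e|-1)^2+R^{-2}\bigr)$. The same bound is trivial if one of the five lengths is not close to $1$. By~\eqref{eq:Dcover}, $\mathsf S(Y)\lesssim\Dist(Y)+1\lesssim R$, and so
\begin{equation}\label{eq:min}
\min\En\le\frac{5\sqrt3}{72}N+\Oh(R).
\end{equation}
For polyhedra, \eqref{eq:min} is Taranovsky's bound~\cite{Taranovsky}.

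\emph{Step 3: minimizers have no large holes.} This is a standard exchange argument; compare~\cite{Gruber04}. Let $X$ be a minimizer with covering radius $H$, attained at $x_0$. The disc of radius $H/2$ about $x_0$ contributes $\gtrsim H^4$ to $\En(X)$, so $H^2\lesssim R$. Then~\eqref{eq:slack} and~\eqref{eq:min} give $\mathsf S(X)\lesssim R$.

By Lemma~\ref{lem:slack}, all but $\Oh(R)$ points of $X$ have a neighbor within distance $2$. By Markov's inequality, for at least half of the points $p$ the integral of $1+\dist(x,p)^2$ over the Voronoi cell of $p$ is $\Oh(1)$. Choose $p$ with both properties. Deleting $p$ raises $\En$ by $\Oh(1)$. Inserting $x_0$ afterwards lowers the distance from at least $3H/4$ to at most $H/4$ on the disc of radius $H/4$ about $x_0$. This lowers $\En$ by $\gtrsim H^4$. By minimality, $H=\Oh(1)$.

\emph{Step 4: conclusion.} The heights $a$ are now bounded, and $a=|e|/2+\Oh(R^{-2})$ for the corresponding edge $e$. Lemma~\ref{lem:slack} gives
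\[
\Dist(X)\lesssim\mathsf S(X)+1\lesssim N^{1/2}.
\]
Corollary~\ref{cor:count} yields the stated numbers of Voronoi cells, and hence of faces. \qed

\end{document}
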